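\documentclass[envcountsame,runningheads]{llncs}

\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Com}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Test}{\mathrm{Test}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\unit}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the Topological Classification\\ of Pairs of Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Two tuples of real square matrices are topologically conjugate if one
homeomorphism of the ambient space carries the first tuple to the second. The
corresponding classification problem has been studied extensively for a single
matrix, and for several systems of linear maps that reduce to a single matrix.

We show that no classification is possible for pairs, even for commuting
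nilpotent matrices of a fixed size. Topological conjugacy of such pairs is
undecidable, and in fact $\Sigma^1_1$-complete, when the entries are integers.
For real entries it is complete analytic, hence not Borel, and it is not
classifiable by countable structures.
\end{abstract}

\section{Introduction}

Recognising when two linear systems differ only by a change of coordinates is a
basic task in algebra, dynamics, and control theory. If the change of
coordinates is linear, or merely a diffeomorphism, the task belongs to linear
algebra. The qualitative theory of dynamical systems, however, allows arbitrary
homeomorphisms. These can identify linear maps with different Jordan forms, and
determining exactly when they do so has required deep tools from geometric
topology.

This paper is about the \textbf{\emph{topological classification problem}} for
several linear maps at once.
\begin{quote}
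  Let $(A_1,\dots,A_k)$ and $(A'_1,\dots,A'_k)$ be tuples of real $N\times N$
  matrices. They are \emph{topologically conjugate} if there is a homeomorphism
  $h$ of $\R^N$ such that
  \[
    h(A_ix)=A'_i\,h(x)\qquad\text{for all $x\in\R^N$ and all $i\le k$.}
  \]
  The problem is to find a criterion for topological conjugacy, preferably an
  algorithmic one, or a complete system of invariants.
\end{quote}

The case $k=1$ goes back to de Rham, who asked whether topologically conjugate
rotations are linearly similar; see~\cite{dR64}. Kuiper and Robbin~\cite{KR73}
gave a complete classification of matrices having no root of unity as an
eigenvalue. For matrices of finite order, Cappell and Shaneson~\cite{CS81}
answered de Rham's question in the negative, whereas Hsiang and
Pardon~\cite{HP82} and Madsen and Rothenberg~\cite{MR88} showed that the answer
is positive in odd order. Hambleton and Pedersen~\cite{HP05} later obtained
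algebraic criteria for such nonlinear similarities.

Sergeichuk and his collaborators extended the problem to systems of linear maps
between several spaces, that is, to representations of quivers. Chains of linear
maps are topologically equivalent only when they are linearly
equivalent~\cite{RS12}. The classification of oriented cycles~\cite{RS14}, and
that of two maps from one space to another~\cite{FRS14}, both reduce to the
classification of a single matrix. These proofs rely on the linear canonical
forms of the systems in question.

Pairs of square matrices lie beyond such methods, since their linear
classification is \emph{wild}, even for commuting nilpotent pairs~\cite{GP69}.
Wildness is not in itself an impossibility result: linear similarity of tuples
is decidable in polynomial time~\cite{CIK97} and has complete numerical
invariants~\cite{Fri83,BF26}. As far as we know, it has been open whether
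topological conjugacy of tuples is decidable, or even Borel. Our first main
result answers both questions. We write $\Com_N$ for the set of pairs $(A,B)$ of
real $N\times N$ matrices such that
\[
  AB=BA\qquad\text{and}\qquad A^3=A^2B=AB^2=B^3=0 .
\]

\begin{theorem}\label{th:undec}
For every sufficiently large fixed $N$, topological conjugacy is
\begin{enumerate}
\item $\Sigma^1_1$-complete, and in particular undecidable, for pairs in
  $\Com_N$ with integer entries; and
\item a complete analytic subset of $\Com_N\times\Com_N$, and in particular not
  Borel.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:sharp}
The matching upper bounds hold for arbitrary tuples, so the theorem gives the
exact complexity of the general problem. It also holds for \emph{three} linear
maps from one space to another, with an independent homeomorphism on each space.
In both forms it is the next case after those treated in~\cite{FRS14}. Indeed,
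if all products of two of $A,B$ vanish, then the pair amounts to two linear maps
from $\R^N/K$ to $K$, where $K=\ker A\cap\ker B$.
\end{remark}

Theorem~\ref{th:undec} rules out complete numerical invariants that are Borel
functions of the entries. It also implies that some integer pairs are conjugate
but not by any computable homeomorphism, as the problem would otherwise be
arithmetical. One might still hope for complete invariants of an algebraic kind,
such as a countable group or graph considered up to isomorphism, because
isomorphism of such objects is not Borel either. Our second main result excludes
these as well.

\begin{theorem}\label{th:turb}
For every sufficiently large $N$, topological conjugacy on $\Com_N$ is not
classifiable by countable structures. This already holds on a line in $\Com_N$
defined over the integers.
\end{theorem}

\begin{remark}
Results of this type are known for nonlinear systems. Foreman and
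Gorodetski~\cite{FG22} showed that topological conjugacy of diffeomorphisms is
not Borel in dimension at least five, and Peng~\cite{Pen25} that it is not
classifiable by countable structures in dimension at least two.
See~\cite{DKKKG26} for Cantor minimal systems, and~\cite{Sal26} for
undecidability in Brin--Thompson groups. In~\cite{FG22,Pen25,DKKKG26} a system
is specified by infinitely many parameters. Here the systems are linear and
range over a real algebraic variety.
\end{remark}

Our proofs rest on the observation that a conjugacy between linear systems can
be made to contain unknown continuous functions, subject to functional equations
of our choice. Several ingredients have precedents. Hilbert's Tenth Problem was
used to prove undecidability for equations in unknown functions by
Adler~\cite{Adl69}. Contracting coordinates, which make an infinite computation
visible at a limit point, are used by Fijalkow \emph{et al.}~\cite{FLOOPW19} to
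prove undecidability for closed invariants of matrix semigroups. That linear
conditions on null sequences can have non-Borel complexity is familiar from the
theory of sets of uniqueness~\cite{KL87}. Finally, our passage to commuting
pairs is a topological counterpart of the reduction of Gelfand and
Ponomarev~\cite{GP69}.

We end this introduction with a word on \emph{invertibility}. Our constructions
make essential use of singular matrices. We do not know whether topological
conjugacy is decidable, or Borel, for tuples of invertible matrices.

\section{Preliminaries}\label{sec:prel}

\subsection{Complexity of sets and equivalence relations}

We refer to~\cite{Kec95,Mos09} for descriptive set theory. An analytic set is
\emph{complete analytic} if every analytic subset of the Cantor space is a
preimage of it under a continuous map. Such a set is not Borel, and the standard
example is the set of trees on $\N$ having an infinite branch.

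A set $S\subseteq\R$ is \emph{effectively analytic}, or $\Sigma^1_1$, if it is
the projection of an effectively closed subset of $\R\times\N^\N$. Projections
of effectively closed sets along other computable Polish spaces are also
effectively analytic. We use the following standard normal form, in which
$\alpha|n$ denotes the prefix of length $n$ of $\alpha\in\N^\N$.

\begin{lemma}[Suslin Form]\label{lem:suslin}
Let $S\subseteq\R$ be effectively analytic. From each non-empty word $\sigma$
over $\N$ one can compute a set $I_\sigma$, which is either empty or an open
interval with rational endpoints and length at most $1$, so that
\[
  s\in S\iff\exists\alpha\in\N^\N\ \ \forall n\ge1\quad s\in I_{\alpha|n}.
\]
\end{lemma}

\begin{proof}
Let $S$ be the projection of $C$, where the complement of $C$ is the union of a
computable sequence of boxes $J_i\times[w_i]$. Here $J_i$ is a rational open
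interval and $[w_i]$ is the set of sequences extending the word $w_i$. Read each
letter of $\sigma$ as the code of a natural number and a bounded rational open
interval. A word $\sigma$ of length $n$ then determines a word $w$ of length $n$
and a last interval $I$. Put $I_\sigma=I$ if $I$ has length at most $2^{-n}$ and
there is no $i\le n$ such that $I\subseteq J_i$ and $w_i$ is a prefix of $w$.
Otherwise put $I_\sigma=\emptyset$. If the coded intervals all contain $s$ and
obey the length bound, then none is discarded if and only if $s$ and the coded
sequence form a point of $C$. \qed
\end{proof}

An equivalence relation $E$ on a Polish space is \emph{Borel reducible} to
another one $E'$ if there is a Borel map $F$ with
$x\,E\,y\iff F(x)\,E'\,F(y)$. It is \emph{classifiable by countable structures}
if it is Borel reducible to isomorphism of countable structures in some
countable language. We need two published theorems.

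\begin{theorem}[Hjorth {\cite[Chap.~3]{Hjo00}}]\label{th:hjorth}
The equivalence relation on $\R^\N$ which relates $\xi$ and $\xi'$ when
$\xi_i-\xi'_i\to0$ is not classifiable by countable structures.
\end{theorem}

\begin{theorem}[Davis, Putnam, Robinson, Matiyasevich~\cite{Mat93}]\label{th:dprm}
For every recursively enumerable $E\subseteq\Z^d$ there are $k\ge d$ and
$Q\in\Z[x_1,\dots,x_k]$ such that $E$ is the projection of
$\{x\in\Z^k\mid Q(x)=0\}$ on the first $d$ coordinates.
\end{theorem}

\subsection{Diagrams of linear maps}

A \emph{diagram}, or quiver representation, is a finite directed multigraph with
a space $V_v=\R^{n_v}$ at each vertex $v$ and a linear map $L:V_v\to V_w$ on
each arrow $v\to w$. The graph and the spaces form its \emph{shape}. A
\emph{conjugacy} between diagrams $\D$ and $\D'$ of the same shape is a family
of homeomorphisms $h_v$ of the spaces $V_v$ such that
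$h_w\circ L=L'\circ h_v$ on every arrow. We write $\D\sim\D'$ if one exists. A
tuple of square matrices is a diagram with one vertex.

Since the maps $L'$ are linear, if $(h_v)$ is a conjugacy then so are
$(h_v-h_v(0))$ and $(c\,h_v)$ for any real $c\ne0$.

An \emph{integer family} is a family $\D(s)$, $s\in\R$, of diagrams of one shape
in which every matrix has the form $L_0+sL_1$ with $L_0,L_1$ integer matrices.

\section{Main results overview}\label{sec:results}

\subsection{Undecidability}

We prove Theorem~\ref{th:undec} by determining all the sets of parameters on
which two integer families can be conjugate.

\begin{theorem}\label{th:loci}
A set $S\subseteq\R$ is effectively analytic if and only if
\[
  S=\{s\in\R\mid P(s)\sim P'(s)\}
\]
for some $N$ and some integer families $P(s),P'(s)$ of pairs in $\Com_N$. For a
given effectively analytic $S$, every sufficiently large $N$ is suitable.
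\end{theorem}

Both theorems are proved in Section~\ref{sec:undec}. Two examples show the
mechanisms involved.

\begin{example}\label{ex:shear}
Let $f:\R\to\R$ be bounded and continuous. The shear
\[
  h(t,x,y)=\big(t,\;x,\;y+t\,f(x/t)\big),
\]
extended by the identity on $t=0$, is a homeomorphism of $\R^3$. It commutes
with $(t,x,y)\mapsto(t,x+t,y)$ exactly when $f(x+1)=f(x)$ for all $x$. It
conjugates $(t,x,y)\mapsto(t,0,0)$ to $(t,x,y)\mapsto(t,0,t)$ exactly when
$f(0)=1$. Linear maps can thus impose functional equations on a conjugacy.
\end{example}

\begin{example}\label{ex:limit}
Consider the equations $\psi(x,1)=f(x)$ and $\psi(x+1,2z)=\psi(x,z)$. They imply
$f(n)=\psi(0,2^{-n})$ for $n\in\N$, so if $\psi$ is continuous then $f(n)$ tends
to $\psi(0,0)$. Conversely, if $f$ is continuous and has a limit at $+\infty$,
then a continuous solution is given by
\[
  \psi(x,z)=f(x-\log_2|z|)\quad(z\ne0),\qquad \psi(x,0)=\lim_{+\infty}f .
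\]
Finitely many equations can therefore express the convergence of a sequence,
with no control on its speed.
\end{example}

\subsection{Non-classifiability}

For $n\ge1$ let $c_n\in\Z[s]$ be the Chebyshev polynomial of degree $(n+3)!$, so
that $c_n(\cos\theta)=\cos((n+3)!\,\theta)$. Theorem~\ref{th:turb} follows from
the existence of a family whose conjugacy class depends only on the asymptotic
behaviour of the sequence $(c_n(s))_n$, and retains most of that behaviour.

\begin{theorem}\label{th:asympt}
For every sufficiently large $N$ there is an integer family $P(s)$ of pairs in
$\Com_N$ such that, for all $s,s'\in(0,1)$:
\begin{enumerate}
\item if $P(s)\sim P(s')$, then $\kappa(c_n(s))-c_n(s')\to0$ for some continuous
  $\kappa:\R\to\R$;
\item if $c_n(s)-c_n(s')\to0$, then $P(s)\sim P(s')$.
\end{enumerate}
\end{theorem}

The proofs are in Section~\ref{sec:turb}. The difficulty is in the second
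item: the family has to compute with $s$, and yet $s$ must not be an invariant.

\begin{example}\label{ex:power}
Let $s,s'\in(0,1)$ and $\gamma=\log s'/\log s$. The power map
$\phi(y)=\sgn(y)|y|^\gamma$ satisfies $\phi(sy)=s'\phi(y)$, so multiplication by
$s$ on a line does not remember $s$. On the other hand, the pairs of scalars
$(s,\frac12)$ and $(s',\frac12)$ are conjugate only if $s=s'$, because a
conjugacy is monotone and so preserves all comparisons between $s^i$ and
$2^{-j}$. Our conjugacies will be power maps on the hyperplane $t=0$, and will
carry out their computations away from it.
\end{example}

\section{Encoding equations in matrices}\label{sec:tools}

This section provides three tools used in both proofs. The first reduces
arbitrary diagrams to pairs in $\Com_N$. The second forces a conjugacy to
preserve chosen coordinates. The third imposes a recursively enumerable set of
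constraints by means of finitely many equations.

\subsection{Two commuting matrices suffice}

\begin{lemma}\label{lem:pairs}
Fix a shape. For every sufficiently large $N$ there is a map $\D\mapsto P_\D$
from diagrams of this shape to $\Com_N$, taking integer families to integer
families, such that $\D\sim\D'$ if and only if $P_\D\sim P_{\D'}$.
\end{lemma}

\begin{proof}
Let $U=\bigoplus_vV_v$. Let $T_1,\dots,T_k$ be the following operators on $U$:
the identity $T_1$, the projection onto each summand, and for each arrow
$L:V_v\to V_w$ the projection onto $V_v$ followed by $L$. A conjugacy $(h_v)$
from $\D$ to $\D'$ with $h_v(0)=0$ gives a conjugacy $\prod_vh_v$ from $(T_i)$
to $(T'_i)$. Conversely, a conjugacy of the tuples commutes with the
projections. It therefore maps each $V_v$ onto itself, and its restrictions form
a conjugacy of the diagrams.

Put $\tau z=(T_1z,\dots,T_kz)\in U^k$, and let $\lambda,\rho:U^{k+1}\to U^k$
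delete the last and the first block respectively. Let $N\ge(2k+2)\dim U$, write
$\R^N=U\times U^{k+1}\times U^k\times O$, and define $P_\D=(A,B)$ by
\[
  A(z,p,m,o)=\big(0,(0,\tau z),\lambda p,0\big),\qquad
  B(z,p,m,o)=\big(0,(\tau z,0),\rho p,0\big).
\]
Both $AB$ and $BA$ map $(z,p,m,o)$ to $(0,0,\tau z,0)$, and all products of
three factors vanish. If $h$ conjugates $(T_i)$ to $(T'_i)$ and $h(0)=0$, then
applying $h$ on every copy of $U$ and the identity on $O$ conjugates $P_\D$ to
$P_{\D'}$.

Conversely, let $H$ conjugate $P_\D$ to $P_{\D'}$, with $H(0)=0$. Since $\tau$
is injective, the subspace $\ker AB=\{z=0\}$ is the same for both pairs, and so
is $A(\ker AB)$, which is the factor $U^k$. Hence $H$ maps each of these
subspaces onto itself. Let $G=(G_1,\dots,G_k)$ be its restriction to $U^k$. For
$p=(p_0,\dots,p_k)$, let $p'$ be the second component of $H(0,p,0,0)$. The
conjugacy equations give $G(\lambda p)=\lambda p'$ and $G(\rho p)=\rho p'$,
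whence
\[
  G_{i+1}(p_0,\dots,p_{k-1})=G_i(p_1,\dots,p_k)\qquad(1\le i<k).
\]
So for all $u_{1-k},\dots,u_{k-1}\in U$, the value $G_i(u_{1-i},\dots,u_{k-i})$
is independent of $i$. Taking $i=1$ shows that it does not depend on the $u_j$
with $j<0$, and taking $i=k$ that it does not depend on those with $j>0$. It is
thus a function $h(u_0)$, and $G=h\times\dots\times h$. In particular $h$ is a
homeomorphism of $U$.

Finally $G$ maps the image $\tau U$ of $AB$ into $\tau'U$. As $T_1$ and $T'_1$
are the identity, this says that $h(T_iz)=T'_ih(z)$ for all $i$ and $z$. \qed
\end{proof}

The same argument applies to the three maps $\lambda$, $\rho$ and
$p\mapsto\tau p_0$ from $U^{k+1}$ to $U^k$, which gives the variant stated in
Remark~\ref{rem:sharp}.

\subsection{Fibred diagrams}\label{sec:fibred}

All the diagrams below contain the \emph{core}, which consists of two vertices
$\R^2$ and $\R$ and three arrows $\R^2\to\R$: the two projections and the sum.
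Every other vertex is \emph{fibred}. This means that it is a space
$\R\times\R^d\times\R^r$ with coordinates $(t,x,y)$, and that each of the
functions $t,x_1,\dots,x_d$ is an arrow to the vertex $\R$ of the core. These
arrows are always present and will not be mentioned again.

\begin{lemma}\label{lem:fibred}
If two such diagrams are conjugate, then they have a conjugacy which is the
identity on the core and has the form
\begin{equation}\label{eq:fibred}
  (t,x,y)\mapsto\big(t,x,H(t,x)(y)\big)
\end{equation}
at each fibred vertex, where $H(t,x)$ is a homeomorphism of $\R^r$ and
$H(t,x)(y)$ is continuous in $(t,x,y)$. Conversely, every map of this form is a
homeomorphism.
\end{lemma}

\begin{proof}
Let $h$ be the homeomorphism at the vertex $\R$. The projections force the one
at $\R^2$ to be $h\times h$, and the sum then forces $h$ to be additive. So $h$
is multiplication by a constant $c\ne0$, and we divide the whole conjugacy by
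$c$. The arrows $t,x_1,\dots,x_d$ now give the form~\eqref{eq:fibred}.
Conversely, \eqref{eq:fibred} is a continuous bijection of a Euclidean space,
hence a homeomorphism by invariance of domain. \qed
\end{proof}

We describe diagrams by means of \emph{function symbols} $f$, each with an arity
$d_f$. To each symbol we attach a fibred vertex $V_f=\R\times\R^{d_f}\times\R$,
and we write $H_f$ for the family in~\eqref{eq:fibred} at this vertex. A
\emph{term} is an expression $f(\alpha(x))$, where $\alpha(x)=Lx+b$ is an affine
map with integer coefficients. We write $\hat\alpha(t,x)=Lx+tb$ for its
homogenisation. Equations involving terms are required to hold for \emph{all
real} values of their variables.

\subsection{Testing equality on a recursively enumerable set}

We want to force two terms to agree at the points of a set $E\subseteq\Z^d$
while leaving them unconstrained everywhere else.

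\begin{lemma}\label{lem:test}
Let $E\subseteq\Z^d$ be recursively enumerable, and let $g(a)$, $g'(a)$ be terms
in the variables $a\in\R^d$. There is a finite set $\Test(g,g',E)$ of equalities
between terms, involving $g$, $g'$ and new symbols $u(a,z)$, with the following
properties.
\begin{enumerate}
\item If functions with values in any set satisfy the equalities, then $g=g'$
  on $E$.
\item For each new symbol $u$ there is a function $\Theta_u(a,z)\in[0,1]$,
  continuous at all points with $a\notin E$, such that whenever $g$ and $g'$
  take values in a real vector space and agree on $E$, the equalities are
  satisfied by
  \begin{equation}\label{eq:mix}
    u(a,z)=\Theta_u(a,z)\,g(a)+\big(1-\Theta_u(a,z)\big)\,g'(a).
  \end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Take $Q\in\Z[x_1,\dots,x_k]$ from Theorem~\ref{th:dprm}. Whenever $x\in\R^k$
appears below, $a$ stands for its first $d$ coordinates. For $m$ large enough,
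$Q(x)$ is the last coordinate of $\mu_K\circ\dots\circ\mu_1(\iota(x))$, where
$\iota(x)=(x,1,-1,0,\dots,0)\in\R^m$ and each step has the form
\[
  \mu_\nu(z)=z+z_iz_j\unit_l\qquad\text{with } l\notin\{i,j\}.
\]
Here $\unit_l$ is a unit vector and $i,j,l$ depend on $\nu$. The new symbols are
$v_0,\dots,v_K$, $w_1,\dots,w_K$ and $u$. The equalities, for $1\le\nu\le K$
and $1\le n\le k$, are
\begin{gather}
  v_K(a,z_1,\dots,z_{m-1},0)=g(a),\label{eq:t1}\\
  w_\nu(a,0,z)=v_\nu(a,z),\qquad
  w_\nu(a,p+1,z)=w_\nu(a,p,z+z_j\unit_l),\label{eq:t2}\\
  v_{\nu-1}(a,z)=w_\nu(a,z_i,z),\label{eq:t3}\\
  u(x,0)=v_0(a,\iota(x)),\qquad u(x,y+\unit_n)=u(x,y),\label{eq:t4}\\
  u(x,x)=g'(a).\label{eq:t5}
\end{gather}

For the first claim, \eqref{eq:t2} gives
$w_\nu(a,p,z)=v_\nu(a,z+pz_j\unit_l)$ for all $p\in\Z$. By~\eqref{eq:t3} we get
$v_{\nu-1}(a,z)=v_\nu(a,\mu_\nu(z))$ for $z\in\Z^m$. If $a\in E$, extend it to
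an integer zero $x$ of $Q$. Then
\[
  g'(a)=u(x,x)=u(x,0)=v_0(a,\iota(x))
  =v_K\big(a,\mu_K\circ\dots\circ\mu_1(\iota(x))\big)=g(a).
\]

For the second claim, put $\omega(q)=\max(0,1-|q|)$ and define continuous
weights by
\begin{gather*}
  \Theta_{v_K}(a,z)=\omega(z_m),\qquad
  \Theta_{v_{\nu-1}}(a,z)=\Theta_{v_\nu}(a,\mu_\nu(z)),\\
  \Theta_{w_\nu}(a,p,z)=\Theta_{v_\nu}(a,z+pz_j\unit_l).
\end{gather*}
Thus $\Theta_{v_0}(a,\iota(x))=\omega(Q(x))$. With $\delta$ denoting the
distance to $\Z^k$, let
\[
  \Theta_u(x,y)=\omega(Q(x))\cdot\frac{\delta(y-x)}{\delta(y)+\delta(y-x)} .
\]
The denominator vanishes only when $x,y\in\Z^k$, and there we take the fraction
to be $1$. If $x\in\Z^k$ and $a\notin E$, then $Q(x)$ is a non-zero integer, so
$\omega(Q(x))=0$. Since the fraction is bounded, $\Theta_u$ is continuous at all
points with $a\notin E$.

If $a\in E$, all the functions~\eqref{eq:mix} take the common value
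$g(a)=g'(a)$, and the equalities hold. If $a\notin E$, it suffices to check that
the weights satisfy them with $1$ in place of $g$ and $0$ in place of $g'$. For
\eqref{eq:t1}--\eqref{eq:t3} this is the definition. For~\eqref{eq:t4}, the
fraction equals $1$ at $y=0$ and is $\Z^k$-periodic in $y$. For~\eqref{eq:t5},
the fraction vanishes at $y=x$ if $x\notin\Z^k$, and $\omega(Q(x))$ vanishes if
$x\in\Z^k$. \qed
\end{proof}

\begin{remark}\label{rem:cont}
Suppose that $g$ and $g'$ are real-valued, depend continuously on $a$ and
possibly on further parameters, and agree for $a\in E$. Then the
functions~\eqref{eq:mix} are jointly continuous in all variables and parameters.
Indeed $u=g'+\Theta_u\cdot(g-g')$, and the bounded factor $\Theta_u$ can be
discontinuous only where $g-g'$ vanishes.
\end{remark}

\section{Undecidability proofs}\label{sec:undec}

\subsection{Proof of Theorem~\ref{th:loci}}

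Two tuples are conjugate if and only if there are $h,h'\in C(\R^N,\R^N)$ such
that $h\circ h'=h'\circ h=\mathrm{id}$ and $h\circ A_i=A'_i\circ h$ for all $i$.
These conditions need only be checked at rational points, so they are
effectively closed in $h$, $h'$ and the matrices. Hence conjugacy is effectively
analytic, which proves one direction.

For the other, fix an effectively analytic $S$ and sets $I_\sigma$ as in
Lemma~\ref{lem:suslin}. We express membership in $S$ first by an infinite linear
system, then by a finite system of functional equations, and finally by a
conjugacy.

\begin{lemma}\label{lem:null}
There are recursively enumerable sets $E_+\subseteq\N^3$ and
$E_\times\subseteq\N^2$ such that $s\in S$ if and only if some real sequence
$\xi_i\to0$ satisfies
\[
  \xi_0=1,\qquad \xi_a+\xi_b=\xi_c\ \text{ for }(a,b,c)\in E_+,\qquad
  s\,\xi_a=\xi_b\ \text{ for }(a,b)\in E_\times .
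\]
\end{lemma}

\begin{proof}
Call a countable family of reals \emph{null} if, for each $\eps>0$, only
finitely many members exceed $\eps$ in absolute value. We use unknowns
$X_\sigma$ and $Y_{\sigma,n}$ for all words $\sigma$ over $\N$ and all $n\in\N$.
When $I_\sigma=(q_\sigma-r_\sigma,q_\sigma+r_\sigma)$ is defined and non-empty,
we also use unknowns $Z_{\sigma,n}$. With $\Lambda$ the empty word, the
equations are
\begin{align*}
  X_\Lambda&=1, & X_\sigma&=0\quad\text{if }I_\sigma=\emptyset,\\
  Y_{\sigma,0}&=X_\sigma, & Y_{\sigma,n+1}&=Y_{\sigma,n}-2X_{\sigma n},\\
  Z_{\sigma,0}&=X_\sigma, &
  r_\sigma Z_{\sigma,n+1}&=sZ_{\sigma,n}-q_\sigma Z_{\sigma,n}.
\end{align*}

Suppose that there is a null solution, and that $X_\sigma\ne0$. Since
$Y_{\sigma,n}\to0$, we have $X_{\sigma n}\ne0$ for some $n$. If moreover
$\sigma\ne\Lambda$, then $I_\sigma\ne\emptyset$ and
$Z_{\sigma,n}=((s-q_\sigma)/r_\sigma)^nX_\sigma\to0$, so $s\in I_\sigma$.
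Starting from $\Lambda$, we obtain a sequence $\alpha$ with $s\in I_{\alpha|k}$
for all $k\ge1$. Hence $s\in S$.

Conversely, given such an $\alpha$, put $X_{\alpha|k}=2^{-k}$ and $X_\sigma=0$
for all other words. The equations determine the remaining unknowns, which
vanish unless $\sigma=\alpha|k$ for some $k$. For $\sigma=\alpha|k$, both
$Y_{\sigma,n}$ and $Z_{\sigma,n}$ are bounded by $2^{-k}$ in absolute value and
tend to $0$ as $n\to\infty$. This solution is therefore null. Moreover, each
summand in each equation is at most $|s|+2$ times the unknown it involves, in
absolute value, because $Z_{\sigma,n}\ne0$ implies $|q_\sigma|\le|s|+1$.

It remains to split every equation other than $X_\Lambda=1$ into additions and
multiplications by $s$, using finitely many fresh unknowns for each. Zero is
defined by $W+W=W$, and summands with a negative rational coefficient are moved
to the other side. A summand $\frac ijW$, with $i,j$ positive integers, is
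defined by additions among the unknowns $\frac ljW$ for $1\le l\le\max(i,j)$.
These are bounded by $\max(|W|,|\frac ijW|)$. In the solution above, each fresh
unknown is thus bounded by $3(|s|+2)$ times the largest original unknown of its
equation. As each original unknown occurs in at most three equations, the
extended solution is still null. We conclude by numbering all unknowns
computably, starting with $X_\Lambda$. \qed
\end{proof}

Let $\Sigma_s$ be the finite system consisting of
\begin{gather*}
  f(0)=1,\qquad g_+(a,b)=f(a)+f(b),\qquad g_\times(a)=s\,f(a),\\
  \psi(x,1)=f(x),\qquad\psi(x+1,2z)=\psi(x,z),\qquad\psi(0,0)=0,\\
  \Test\big(g_+(a,b),f(c),E_+\big),\qquad
  \Test\big(g_\times(a),f(b),E_\times\big),
\end{gather*}
where all symbols denote real-valued functions.

\begin{lemma}\label{lem:fun}
If $\Sigma_s$ has a continuous solution, then $s\in S$. If $s\in S$, then
$\Sigma_s$ has a bounded continuous solution.
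\end{lemma}

\begin{proof}
Given a continuous solution, $\xi_i=f(i)$ tends to $0$ by
Example~\ref{ex:limit}, and satisfies the equations of Lemma~\ref{lem:null} by
Lemma~\ref{lem:test}. Conversely, given $\xi$ as in Lemma~\ref{lem:null}, let
$f$ be its piecewise linear interpolation, equal to $1$ on $(-\infty,0]$. Define
$g_+$ and $g_\times$ by their equations, $\psi$ as in Example~\ref{ex:limit},
and the remaining symbols by~\eqref{eq:mix}. All these functions are bounded,
and the last ones are continuous by Remark~\ref{rem:cont}. \qed
\end{proof}

We now build integer families of diagrams $\D(s)$ and $\D'(s)$. Both contain the
core and the vertex $V_u$ of every symbol $u$ of $\Sigma_s$. Each equation of
$\Sigma_s$ has the form
\[
  \sum_{j=1}^r\beta_j\,u_j(\alpha_j(x))=b\qquad(x\in\R^m),
\]
where the $u_j$ are symbols, $b\in\Z$, and each $\beta_j$ is an integer or
$\pm s$. For this equation we add a fibred vertex $\R\times\R^m\times\R^r$ with
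the following arrows.
\begin{itemize}
\item For each $j$, the arrow $(t,x,y)\mapsto(t,\hat\alpha_j(t,x),y_j)$ to
  $V_{u_j}$, in both diagrams.
\item An arrow to the vertex $\R$ of the core, which is $\sum_j\beta_jy_j$ in
  $\D(s)$ and $\sum_j\beta_jy_j-bt$ in $\D'(s)$.
\end{itemize}
Consider conjugacies of the form given by Lemma~\ref{lem:fibred}. The arrows of
the first kind say that, at the vertex of the equation, the conjugacy applies
$H_{u_j}(t,\hat\alpha_j(t,x))$ to each $y_j$. The last arrow then says that
\begin{equation}\label{eq:lin}
  \sum_j\beta_j\,H_{u_j}\big(t,\hat\alpha_j(t,x)\big)(y_j)-bt=\sum_j\beta_jy_j .
\end{equation}
So $\D(s)\sim\D'(s)$ if and only if there are jointly continuous families of
homeomorphisms $H_u(t,x)$ of $\R$ satisfying all the identities~\eqref{eq:lin}.

Given such families, setting $t=1$ and $y=0$ shows that the functions
$u(x)=H_u(1,x)(0)$ form a continuous solution of $\Sigma_s$. Conversely, given a
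bounded continuous solution, put $H_u(t,x)(y)=y+t\,u(x/t)$ for $t\ne0$ and
$H_u(0,x)(y)=y$. These families are jointly continuous and
satisfy~\eqref{eq:lin}. By Lemma~\ref{lem:fun}, $\D(s)\sim\D'(s)$ if and only if
$s\in S$, and Lemma~\ref{lem:pairs} completes the proof. \qed

\subsection{Proof of Theorem~\ref{th:undec}}

The upper bounds were established at the start of the previous proof. For the
lower bounds, code trees on $\N$ by points of a middle-third Cantor set placed
in $[-2,-1]$. Let $S$ be the union of a $\Sigma^1_1$-complete subset of $\N$ and
the set of codes of trees having an infinite branch. Then $S$ is effectively
analytic and complete analytic, and $S\cap\N$ is $\Sigma^1_1$-complete. Apply
Theorem~\ref{th:loci} to this one set. The map $s\mapsto(P(s),P'(s))$ is a
continuous reduction of $S$ to conjugacy on $\Com_N$. Its restriction to $\N$ is
a computable reduction of $S\cap\N$ to conjugacy of integer pairs. \qed

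\section{Non-classifiability proofs}\label{sec:turb}

We first construct the family of Theorem~\ref{th:asympt}, then prove its two
properties, and finally deduce Theorem~\ref{th:turb}. By Lemma~\ref{lem:pairs}
it is enough to construct an integer family of diagrams. This time the values of
the symbols are homeomorphisms of $\R$, and no arrow adds two fibre coordinates.

\subsection{The construction}

By Horner's rule, the polynomial $c_n(s)$ is obtained from $0$ by a computable
sequence of $\ell_n$ steps, each of which adds $1$, subtracts $1$, or multiplies
by $s$. Choose computably pairwise disjoint \emph{blocks} of integers
$\{b_n,\dots,b_n+\ell_n\}$, for $n\ge1$, with
\begin{equation}\label{eq:far}
  b_n\ge(n+\ell_n)^2 .
\end{equation}
For $i$ in block $n$, let $v_i(s)$ be the value after $i-b_n$ steps. Then
$v_{b_n}=0$, $v_{b_n+\ell_n}=c_n$, and $|v_i(s)|\le\ell_n$ for $s\in(0,1)$. We
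define four recursively enumerable sets.
\begin{itemize}
\item $E_0=\{b_n\mid n\ge1\}$.
\item $E_+$ contains $(i,i+1)$ if the step from $i$ to $i+1$ adds $1$, and
  $(i+1,i)$ if it subtracts $1$. Thus $v_b=v_a+1$ for $(a,b)\in E_+$.
\item $E_\times$ contains $(i,i+1)$ if that step is a multiplication. Thus
  $v_b=s\,v_a$ for $(a,b)\in E_\times$.
\item $E_{\mathrm{out}}=\{(b_n+\ell_n,n)\mid n\ge1\}$.
\end{itemize}
Take unary symbols $f,f_0,f_+,f_\times,g$ and a binary symbol $\psi$. Let
$\Gamma$ be the following set of equalities between terms:
\begin{gather*}
  \Test\big(f_0(a),f(a),E_0\big),\qquad\Test\big(f_+(a),f(b),E_+\big),\\
  \Test\big(f_\times(a),f(b),E_\times\big),\qquad
  \Test\big(f(a),g(b),E_{\mathrm{out}}\big),\\
  \psi(x,1)=g(x),\qquad\psi(x+1,2z)=\psi(x,z).
\end{gather*}

The diagram $\D(s)$ contains the core and the vertex $V_u$ of every symbol $u$
of $\Gamma$. For each equality $u_1(\alpha_1(x))=u_2(\alpha_2(x))$ of $\Gamma$,
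with $x\in\R^m$, it contains a fibred vertex $\R\times\R^m\times\R$ with the two
arrows $(t,x,y)\mapsto(t,\hat\alpha_j(t,x),y)$ to $V_{u_j}$. Finally it has
three arrows
\[
  V_{f_0}\to V_{f_0},\qquad V_f\to V_{f_+},\qquad V_f\to V_{f_\times},
\]
which keep $(t,x)$ and replace $y$ by $0$, by $y+t$ and by $sy$ respectively.

By Lemma~\ref{lem:fibred}, $\D(s)\sim\D(s')$ if and only if there are jointly
continuous families $H_u(t,x)$ of homeomorphisms of $\R$ such that
\begin{equation}\label{eq:gamma}
  H_{u_1}\big(t,\hat\alpha_1(t,x)\big)=H_{u_2}\big(t,\hat\alpha_2(t,x)\big)
\end{equation}
for each equality of $\Gamma$, and such that at every point $(t,x)$
\begin{equation}\label{eq:ops}
  H_{f_0}(0)=0,\qquad H_{f_+}(y+t)=H_f(y)+t,\qquad
  H_{f_\times}(sy)=s'H_f(y).
\end{equation}
From now on $s,s'\in(0,1)$ are fixed. We write $c_n,v_i$ for the values at $s$
and $c'_n,v'_i$ for the values at $s'$. Note that $|c_n|,|c'_n|\le1$.

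\subsection{Proof of Theorem~\ref{th:asympt}, first item}

Given a conjugacy, put $h_i=H_f(1,i)$. The maps $x\mapsto H_u(1,x)$ satisfy
$\Gamma$. Hence Lemma~\ref{lem:test} and~\eqref{eq:ops} give $h_{b_n}(0)=0$,
together with
\[
  h_b(y+1)=h_a(y)+1\ \text{ for }(a,b)\in E_+,\qquad
  h_b(sy)=s'h_a(y)\ \text{ for }(a,b)\in E_\times .
\]
By induction along each block, $h_i(v_i)=v'_i$. At the end of block $n$ we have
\[
  h_{b_n+\ell_n}=H_g(1,n)=H_\psi\big(1,(0,2^{-n})\big).
\]
This homeomorphism maps $c_n$ to $c'_n$. By joint continuity it converges
uniformly on $[-1,1]$ to $\kappa=H_\psi(1,(0,0))$, so $\kappa(c_n)-c'_n\to0$.
\qed

\subsection{Proof of Theorem~\ref{th:asympt}, second item}

Assume that $c_n-c'_n\to0$, and let $\phi$ be the power map of
Example~\ref{ex:power}. We repeatedly use the fact that a convex combination of
increasing homeomorphisms of $\R$ is again one.

Call a family of increasing homeomorphisms $F^t(x)$ of $\R$, indexed by $t\ne0$
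and $x\in\R^d$, \emph{admissible} if $F^t(x)(y)$ is continuous in $(t,x,y)$ and,
for every $C>0$,
\[
  \sup\big\{|F^t(x)(y)-\phi(y)|\ :\ \|tx\|\le C,\ |y|\le C\big\}\to0
  \qquad\text{as }t\to0 .
\]
In that case $H(t,x)=F^t(x/t)$, extended by $H(0,x)=\phi$, is jointly
continuous. At $t=0$, the map $\phi$ satisfies~\eqref{eq:gamma}
and~\eqref{eq:ops}. It therefore suffices to find an admissible family $F_u$ for
each symbol $u$ such that, for every fixed $t\ne0$, the maps $x\mapsto F^t_u(x)$
satisfy $\Gamma$ and~\eqref{eq:ops}.

\paragraph{The symbols $g$ and $\psi$.}
Put
\[
  \kappa^t(y)=
  \begin{cases}
    y&\text{if }|y|\le|t|,\\
    \sgn(y)\big(|t|+\phi(|y|-|t|)\big)&\text{otherwise.}
  \end{cases}
\]
This is continuous in $(t,y)\in\R^2$, and $\kappa^0=\phi$. Let
$\chi:\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,1]$ and to $1$ on
$[2,\infty)$. For $n\ge1$ define the increasing homeomorphism
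\[
  k^t_n(y)=\big(1-\chi(n|t|)\big)\big(tc'_n+\phi(y-tc_n)\big)
  +\chi(n|t|)\big(\kappa^t(y)+t(c'_n-c_n)\big).
\]
We have three properties.
\begin{itemize}
\item[(a)] $k^t_n(tc_n)=tc'_n$, because $|tc_n|\le|t|$.
\item[(b)] As $n\to\infty$, $k^t_n(y)\to\kappa^t(y)$ locally uniformly in
  $t\ne0$ and $y$, because $\chi(n|t|)$ is eventually $1$ and $c'_n-c_n\to0$.
\item[(c)] As $t\to0$, $k^t_n(y)\to\phi(y)$ uniformly in $n$ and in bounded $y$,
  because both maps in the convex combination do so.
\end{itemize}
Let $F^t_g(n)=k^t_n$ for integers $n\ge1$, interpolate linearly between
consecutive integers, and let $F^t_g(x)=k^t_1$ for $x\le1$. Put
$F^t_\psi(x,z)=F^t_g(x-\log_2|z|)$ for $z\ne0$ and $F^t_\psi(x,0)=\kappa^t$. The
two equalities involving $\psi$ hold. Both families are admissible: (b) gives
continuity at $z=0$, and (c) gives the limit as $t\to0$.

\paragraph{The symbol $f$.}
We pull $k^t_n$ back along block $n$. For $i$ in this block, let $m_i$ be the
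number of multiplications between $i$ and the end of the block, and put
\begin{equation}\label{eq:pull}
  F^t_f(i)(y)=tv'_i+(s')^{-m_i}
  \Big(k^t_n\big(tc_n+s^{m_i}(y-tv_i)\big)-tc'_n\Big).
\end{equation}
Put $F^t_f(i)=\phi$ for integers outside all blocks, and interpolate linearly.
This is a jointly continuous family of increasing homeomorphisms.

To see that it is admissible, suppose $|tx|\le C$. Then $F^t_f(x)$ is a convex
combination of two maps $F^t_f(i)$ with $|i|\le C/|t|+1$. If such an $i$ lies in
block $n$, then~\eqref{eq:far} gives
\[
  (n+\ell_n)|t|\le\eps(t),\qquad\text{where }\eps(t)=\sqrt{C|t|+t^2}.
\]
Once $\eps(t)\le1$ we have $\chi(n|t|)=0$. Since $\phi(sy)=s'\phi(y)$,
formula~\eqref{eq:pull} then reduces to
\[
  F^t_f(i)(y)=tv'_i+\phi(y-tv_i),\qquad\text{with }|tv_i|,|tv'_i|\le\eps(t).
\]
As $\eps(t)\to0$, this tends to $\phi(y)$ with the required uniformity.

\paragraph{The symbols $f_0$, $f_+$ and $f_\times$.}
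Define
\begin{gather*}
  F^t_{f_0}(x)(y)=F^t_f(x)(y)-F^t_f(x)(0),\\
  F^t_{f_+}(x)(y)=F^t_f(x)(y-t)+t,\qquad
  F^t_{f_\times}(x)(y)=s'F^t_f(x)(y/s).
\end{gather*}
These families satisfy~\eqref{eq:ops}. They are admissible because $\phi(0)=0$
and $s'\phi(y/s)=\phi(y)$.

\paragraph{The tests.}
We read off from~\eqref{eq:pull} that the two terms of each test agree on the
set being tested.
\begin{itemize}
\item At $i=b_n$ we have $v_i=v'_i=0$, so $F^t_f(i)(0)=0$ by (a). Hence
  $F^t_{f_0}(i)=F^t_f(i)$.
\item If $(a,b)\in E_+$, then $m_b=m_a$, $v_b=v_a+1$ and $v'_b=v'_a+1$. Hence
  $F^t_f(b)(y+t)=F^t_f(a)(y)+t$, that is, $F^t_{f_+}(a)=F^t_f(b)$.
\item If $(a,b)\in E_\times$, then $m_b=m_a-1$, $v_b=sv_a$ and $v'_b=s'v'_a$.
  Hence $F^t_f(b)(sy)=s'F^t_f(a)(y)$, that is, $F^t_{f_\times}(a)=F^t_f(b)$.
\item At $i=b_n+\ell_n$ we have $m_i=0$, $v_i=c_n$ and $v'_i=c'_n$. Hence
  $F^t_f(i)=k^t_n=F^t_g(n)$.
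\end{itemize}
We may therefore define the remaining symbols by~\eqref{eq:mix}, in the vector
space of all functions $\R\to\R$, and all equalities of $\Gamma$ then hold. The
resulting families are jointly continuous by Remark~\ref{rem:cont}, with
parameters $(t,y)$. Their value at a point is a convex combination of two values
of admissible families, taken at coordinates of that point. So they are
admissible too, and $\D(s)\sim\D(s')$. \qed

\subsection{Proof of Theorem~\ref{th:turb}}

We give a Borel reduction from the relation of Theorem~\ref{th:hjorth} to the
relation $P(s)\sim P(s')$.

Given $\xi\in\R^\N$, consider the numbers $\max(0,\min(1,\xi_i-m))$ for $i\in\N$
and $m\in\Z$, together with infinitely many copies of each rational in $[0,1]$.
List them, in an order independent of $\xi$, as $\eta_1,\eta_2,\dots$, and
define $\eta'$ from $\xi'$ in the same way. For a given $i$, the entries of
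$\eta$ and $\eta'$ differ for only finitely many $m$, and the largest difference
lies between $\frac12\min(1,|\xi_i-\xi'_i|)$ and $|\xi_i-\xi'_i|$. Therefore
\[
  \xi_i-\xi'_i\to0\iff\eta_n-\eta'_n\to0 .
\]

Next let $\theta_0=\frac12$, and let $\theta_n$ be the least
$\theta\ge\theta_{n-1}$ with $\cos((n+3)!\,\theta)=\eta_n$. Then
$\theta_n-\theta_{n-1}\le2\pi/(n+3)!$. The sequence thus converges to some
$\theta\in[\frac12,1]$, and $(n+3)!\,(\theta-\theta_n)\le4\pi/(n+4)$. The number
$s(\xi)=\cos\theta$ lies in $(0,1)$, is a Borel function of $\xi$, and satisfies
\[
  c_n(s(\xi))-\eta_n\to0 .
\]

If $\eta_n-\eta'_n\to0$, then $P(s(\xi))\sim P(s(\xi'))$ by the second item of
Theorem~\ref{th:asympt}. Conversely, suppose that these pairs are conjugate, and
let $\kappa$ be given by the first item. As $\kappa$ is uniformly continuous on
$[-1,1]$, we have $\kappa(\eta_n)-\eta'_n\to0$. Along the copies of a rational
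$q\in[0,1]$ this gives $\kappa(q)=q$. So $\kappa$ is the identity on $[0,1]$,
and $\eta_n-\eta'_n\to0$. The map $\xi\mapsto P(s(\xi))$ is therefore a Borel
reduction, and Theorem~\ref{th:hjorth} concludes the proof. \qed

\begin{thebibliography}{99}

\bibitem{Adl69}
A.~Adler.
Some recursively unsolvable problems in analysis.
\emph{Proc. Amer. Math. Soc.}, 22:523--526, 1969.

\bibitem{BF26}
K.~Bongartz and S.~Friedland.
Complete invariants for simultaneous similarity.
arXiv:2601.00379, 2026.

\bibitem{CS81}
S.~E. Cappell and J.~L. Shaneson.
Non-linear similarity.
\emph{Ann. of Math.}, 113:315--355, 1981.

\bibitem{CIK97}
A.~Chistov, G.~Ivanyos, and M.~Karpinski.
Polynomial time algorithms for modules over finite dimensional algebras.
In \emph{Proc. ISSAC}, pages 68--74, 1997.

\bibitem{DKKKG26}
K.~Deka, K.~Kasprzak, P.~Kunde, D.~Kwietniak, and F.~Garc\'ia-Ramos.
The conjugacy and flip conjugacy problem for Cantor minimal systems.
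arXiv:2609.14656, 2026.

\bibitem{FLOOPW19}
N.~Fijalkow, E.~Lefaucheux, P.~Ohlmann, J.~Ouaknine, A.~Pouly, and J.~Worrell.
On the Monniaux Problem in abstract interpretation.
In \emph{Proc. SAS}, 2019. arXiv:1907.08257.

\bibitem{FG22}
M.~Foreman and A.~Gorodetski.
Anti-classification results for smooth dynamical systems.
arXiv:2206.09322, 2022.

\bibitem{Fri83}
S.~Friedland.
Simultaneous similarity of matrices.
\emph{Adv. in Math.}, 50:189--265, 1983.

\bibitem{FRS14}
V.~Futorny, T.~Rybalkina, and V.~V. Sergeichuk.
Regularizing decompositions for matrix pencils and a topological classification
of pairs of linear mappings.
\emph{Linear Algebra Appl.}, 450:121--137, 2014.

\bibitem{GP69}
I.~M. Gelfand and V.~A. Ponomarev.
Remarks on the classification of a pair of commuting linear transformations in a
finite-dimensional space.
\emph{Funct. Anal. Appl.}, 3:325--326, 1969.

\bibitem{HP05}
I.~Hambleton and E.~K. Pedersen.
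Topological equivalence of linear representations for cyclic groups:~I.
\emph{Ann. of Math.}, 161:61--104, 2005.

\bibitem{Hjo00}
G.~Hjorth.
\emph{Classification and Orbit Equivalence Relations}.
Amer. Math. Soc., 2000.

\bibitem{HP82}
W.-C. Hsiang and W.~Pardon.
When are topologically equivalent orthogonal transformations linearly
equivalent?
\emph{Invent. Math.}, 68:275--316, 1982.

\bibitem{Kec95}
A.~S. Kechris.
\emph{Classical Descriptive Set Theory}.
Springer, 1995.

\bibitem{KL87}
A.~S. Kechris and A.~Louveau.
\emph{Descriptive Set Theory and the Structure of Sets of Uniqueness}.
Cambridge University Press, 1987.

\bibitem{KR73}
N.~H. Kuiper and J.~W. Robbin.
Topological classification of linear endomorphisms.
\emph{Invent. Math.}, 19:83--106, 1973.

\bibitem{MR88}
I.~Madsen and M.~Rothenberg.
On the classification of $G$-spheres~I: Equivariant transversality.
\emph{Acta Math.}, 160:65--104, 1988.

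\bibitem{Mat93}
Yu.~V. Matiyasevich.
\emph{Hilbert's Tenth Problem}.
MIT Press, 1993.

\bibitem{Mos09}
Y.~N. Moschovakis.
\emph{Descriptive Set Theory}.
Amer. Math. Soc., second edition, 2009.

\bibitem{Pen25}
B.~Peng.
Anti-classification results for conjugacy of diffeomorphisms on manifolds.
arXiv:2505.09491, 2025.

\bibitem{dR64}
G.~de~Rham.
Reidemeister's torsion invariant and rotations of $S^n$.
In \emph{Differential Analysis (Bombay Colloquium)}, pages 27--36. Oxford
University Press, 1964.

\bibitem{RS12}
T.~Rybalkina and V.~V. Sergeichuk.
Topological classification of chains of linear mappings.
\emph{Linear Algebra Appl.}, 437:860--869, 2012.

\bibitem{RS14}
T.~Rybalkina and V.~V. Sergeichuk.
Topological classification of oriented cycles of linear mappings.
arXiv:1401.2550, 2014.

\bibitem{Sal26}
V.~Salo.
Conjugacy problems in higher-dimensional Thompson groups.
arXiv:2610.11124, 2026.

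\end{thebibliography}

\end{document}
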